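# The classification of finite algebraic triangulated categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the algebraic triangulated categories with finitely many indecomposables over an algebraically closed field of any characteristic. A connected one is determined by its Auslander–Reiten quiver and one further discrete invariant, whose values we list. Non-standard categories exist exactly in characteristics 2, 3 and 5. As an application, every twisted 3-periodic algebra over any field is periodic.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p\ge 0$. A $k$-linear additive category is *finite* if it is Hom-finite, idempotent complete, and has finitely many indecomposables. It is then the category $\operatorname{proj}\Lambda$ of finitely generated projective left modules over a basic algebra $\Lambda$. It is *connected* if $\Lambda$ is. A finite triangulated category is *standard* if $\Lambda$ is the mesh algebra of its Auslander–Reiten (AR) quiver, and *algebraic* if it has a dg enhancement.

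### Previous results

We use two structure theorems.

**(XZA)** (Xiao–Zhu [XZ], Amiot [Am].) A connected finite triangulated category has AR triangles. Its AR quiver is $\mathbb Z\Delta/G$, where $\Delta$ is a Dynkin tree of type $A$, $D$ or $E$ and $G$ acts freely. The translation quiver determines $\Delta$, and determines $G$ up to conjugacy.

**(M)** (Muro [Mu].) Let $\Lambda$ be basic and self-injective. Then $\operatorname{proj}\Lambda$ has an algebraic triangulated structure if and only if $\Omega^3_{\Lambda^e}\Lambda$ is stably isomorphic to an invertible bimodule. If $\Lambda$ is connected and $\Lambda\neq k$, the suspension is then unique up to isomorphism, and the dg enhancement is unique up to Morita equivalence.

Hanihara [Han] showed that the same condition, *twisted 3-periodicity*, characterizes the existence of any triangulated structure. Standard algebraic categories are orbit categories of derived categories of Dynkin quivers [Am, Ke]. What remained, as Muro points out, was to classify the non-standard ones.

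Non-standard examples in characteristic 2 are due to Riedtmann [Ri] and to Białkowski, Erdmann and Skowroński [BES1, ES]. The latter authors classified the generalized Dynkin types $\mathbb L_n$ and $\mathbb C_n$ [BES2, BES3]. Białkowski [Bi] proved triviality results in types $\mathbb E_n$ and $\mathbb F_4$ for deformations satisfying an admissibility condition. Kaplan [Ka] showed that multiplicative and additive preprojective algebras differ exactly in bad characteristic. Takashima [Ta] determined which rational double points have a standard singularity category.

We give the complete classification.

### The classification

Fix a Dynkin tree $\Delta\ne A_1$, with Coxeter number $h$ and a 2-colouring $\chi:\Delta_0\to\mathbb Z/2$. The quiver $\mathbb Z\Delta$ has vertices $(\delta,i)$ with $i\equiv\chi(\delta)\pmod 2$, and arrows $(\delta,i)\to(\delta',i+1)$ for adjacent $\delta,\delta'$. Its automorphisms are the maps
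$$[\varphi,s]:(\delta,i)\mapsto(\varphi\delta,i+s),\qquad \varphi\in\operatorname{Aut}\Delta .$$
Here $s$ is odd if $\Delta=A_n$ with $n$ even and $\varphi\neq1$, and $s$ is even otherwise. Put $t=\tau^{-1}=[1,2]$.

Every $[\varphi,0]$ fixes a vertex. So the group in (XZA) is generated by a unique $g=[\varphi,s]$ with $s>0$. We call $(\Delta,g)$, up to conjugacy, a *type*. We write $\Delta$, ${}^2\Delta$ or ${}^3\Delta$ according to the order of $\varphi$.

Define a finite set $B=B(\Delta,g,p)$ of positive integers by the following table. In all unlisted cases $B=\varnothing$.

| $p$ | diagram | $s$ | $B$ |
|---|---|---|---|
| 2 | ${}^2A_n$ | any | odd $j$ with $js\le n-3$ |
| 2 | $D_n$ | $s\equiv2 \bmod 4$ | odd $j$ with $js\le 2n-6$ |
| 2 | ${}^2D_n$ | $s\equiv0 \bmod 4$ | odd $j$ with $js\le 2n-6$ |
| 2 | $E_6$ | $2$ | $\{1\}$ |
| 2 | ${}^2E_6$ | $2$ or $8$ | $\{1\}$ |
| 2 | $E_7$ | any | $j$ with $js\in\{2,6,14\}$ |
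| 2 | $E_8$ | any | $j$ with $js\in\{2,6,14,26\}$ |
| 3 | $E_6,\ E_7$ | any | $j$ with $js=4$ |
| 3 | ${}^2E_6$ | $2$ | $\{2\}$ |
| 3 | $E_8$ | any | $j$ with $js\in\{4,16\}$ |
| 5 | $E_8$ | any | $j$ with $js=8$ |

Note that **no element of $B$ is divisible by $p$**.

Put $Q=\mathbb Z\Delta/\langle g\rangle$. For $j\in B$ we choose a path $c_j$ in $Q$ of length $2+js$, from some vertex $v$ to $tv$. In type $A$, any such path will do.

In types $D$ and $E$, let $x,y,z$ be the walks of length two from the branch vertex into the three arms and back, in order of increasing arm length. Then $c_j$ is a lift of the following word of $l=1+js/2$ letters:

- for $p=2$: the alternating word $xyx\cdots$, except for ${}^2E_6$, where we take $yzy\cdots$;
- for $p=3$: $(xy^2)^{l/3}$;
- for $p=5$: $xyxy^2$.

Let $\Lambda(\Delta,g,\infty)$ be the mesh algebra of $Q$. Define $\Lambda(\Delta,g,j)$ by adding $c_j$ to the one mesh relation parallel to it, keeping the other mesh relations, and setting all paths of length greater than $h$ equal to zero.

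**Theorem A.**

1. *Every connected finite triangulated category, other than those with underlying category $\operatorname{mod}k$, is $k$-linearly equivalent to $\operatorname{proj}\Lambda(\Delta,g,j)$ for a unique type $(\Delta,g)$ and a unique $j\in B\cup\{\infty\}$. All these triples occur.*
2. *The same triples classify the algebraic ones up to triangle equivalence, and their dg enhancements up to Morita equivalence.*

Connectedness is no restriction. AR triangles show that each non-semisimple block is stable under suspension. The semisimple blocks are permuted in cycles, and each cycle gives a factor $D^b(k)/[n]$ (compare [Ke]).

**Corollary B.** *If $p=0$ or $p\geq7$, every finite triangulated category is standard, and every algebraic one is a finite product of orbit categories $D^b(k\Delta)/\Phi$. For $p=2,3,5$ there are non-standard ones.*

The periodicity conjecture asserted that twisted periodic algebras are periodic. Enomoto [En] recently disproved it in period 4. We show that it holds in period 3.

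**Corollary C.** *Let $\Lambda$ be a finite-dimensional algebra over an arbitrary field, with $\Omega^3_{\Lambda^e}\Lambda\cong{}_1\Lambda_\alpha$ for an automorphism $\alpha$. Then $\Omega^N_{\Lambda^e}\Lambda\cong\Lambda$ for some $N>0$.*

**Remarks.**

1. The table recovers the results for $\mathbb L_n$ (type ${}^2A_{2n}$, $s=1$) and $\mathbb C_n$ (type ${}^2D_{n+1}$, $s=2$). It gives exactly one non-standard form for Riedtmann's quivers $\mathbb ZD_{3n}/\tau^{2n-1}$, $n\geq2$. For $g=t$, the number $|B|+1$ equals the number of rational double points of type $\Delta$ in Artin's list [Ar], in every characteristic.
2. We impose no admissibility condition on the deforming terms, and Proposition 2.1 shows that none is needed. This is why types $E_6$ and ${}^2E_6=\mathbb F_4$ have non-standard forms here, although the admissible deformations studied in [Bi] are trivial.
3. A finite category can also carry non-algebraic triangulations [DM, HL]. Part 1 of the theorem covers their underlying categories. We do not classify their classes of triangles.

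**Outline.** Section 2 identifies finite triangulated categories with arbitrary higher-order perturbations of the mesh relations. Section 3 makes this an orbit problem for a unipotent group. Section 4 computes the obstruction spaces. Section 5 shows that the first non-zero obstruction absorbs all later ones.

## 2. Perturbed mesh relations

Paths are composed from left to right. Let $A$ be the quotient of $kQ$ by the paths of length greater than $h$, and let $J$ be its radical. The quiver $Q$ has no multiple arrows. For an arrow $a:v\to v'$, let $\sigma a:v'\to tv$ be the arrow completing the mesh. Put
$$m_v=\sum_{a:\,v\to v'}a\cdot\sigma a,\qquad m=\sum_v m_v,\qquad V=\bigoplus_v e_vJ^2e_{tv}.$$
Lengths of parallel paths are congruent modulo $s$. Thus $V=\bigoplus_{j\ge0}V_j$, where $V_j$ is spanned by paths of length $2+js$. We call $j$ the *weight*.

For $r\in V$, write $r_v=e_vr$. Let $I(r)$ be the ideal generated by $r$, and put $\Lambda_r=A/I(r)$.

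We recall the standard properties of the mesh algebra $\Lambda_m$, valid over any field. It is self-injective and vanishes in degrees greater than $h-2$. Its left and right socles are its part of degree $h-2$. For every $v$, left multiplication by $(\sigma a)_a$ and $(a)_a$ gives an exact sequence
$$0\to\operatorname{soc}(e_{tv}\Lambda_m)\to e_{tv}\Lambda_m\to\bigoplus_{a:\,v\to v'}e_{v'}\Lambda_m\to e_v\Lambda_m\to S_v\to0. \tag{2.1}$$
These facts follow from AR triangles and Serre duality in $D^b(k\Delta)$, whose category of indecomposables is the mesh category of $\mathbb Z\Delta$ [Hap]; see also [BBK]. By (2.1), $\dim\Lambda_m$ is independent of the field.

**Proposition 2.1.** *Over any field, let $r\in m+V_{>0}$ and $\Lambda=\Lambda_r$. Then $\operatorname{gr}\Lambda=\Lambda_m$ for the radical filtration. Moreover, $\Lambda$ is self-injective with socle $\operatorname{rad}^{h-2}\Lambda$, and $\Omega^3_{\Lambda^e}\Lambda\cong{}_1\Lambda_\alpha$ for an automorphism $\alpha$.*

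*Proof.* Clearly $\operatorname{gr}\Lambda$ is a quotient of $\Lambda_m$, so $J^{h-1}\subset I(r)$. Choose a set $\mathcal P$ of paths forming a basis of $\Lambda_m$. It spans $\Lambda$, so $I(r)=Ar\,k\mathcal P+JI(r)$. By Nakayama's lemma, $I(r)/J^{h-1}$ is spanned by the composable products
$$q\,r_v\,b,\qquad q\text{ a path},\quad b\in\mathcal P,\quad |q|+2+|b|\le h-2 .$$

For $r=m$ these products are linearly independent. Indeed, by (2.1) the $m_vb$ in this range are independent modulo $JI(m)$. So in a homogeneous linear relation, the terms with $|q|=0$ have coefficient zero. Sort the other terms by their first arrow, cancel that arrow, and use induction on the degree.

Hence $\dim I(r)\le\dim I(m)$, which proves $\operatorname{gr}\Lambda=\Lambda_m$. Taking leading terms shows that both socles of $\Lambda$ equal $\operatorname{rad}^{h-2}\Lambda$. So $\Lambda$ is self-injective by Nakayama's criterion.

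Write $r_v=\sum_a ab_a$ with $b_a\in\sigma a+J^2$. We obtain a filtered complex
$$e_{tv}\Lambda\to\bigoplus_{a} e_{v'}\Lambda\to e_v\Lambda\to S_v\to0$$
whose associated graded is the corresponding part of (2.1). It is therefore exact, and its left-hand map has a one-dimensional kernel. Thus $\Omega^3S_v=\operatorname{soc}(e_{tv}\Lambda)$, and $\Omega^3$ permutes the simple modules.

We finish as in [GSS]. The bimodule $L=\Omega^3_{\Lambda^e}\Lambda$ is projective on each side, and $S_v\otimes_\Lambda L\cong\Omega^3S_v$. So $L$ is free of rank one on the left, and $L\cong{}_1\Lambda_\alpha$ for an endomorphism $\alpha$. As a right module, $L$ is projective, has dimension $\dim\Lambda$, and maps onto $\Lambda/\operatorname{rad}\Lambda$. It is therefore free. Hence $\alpha$ is injective, and so bijective. ∎

**Proposition 2.2.** *A finite triangulated category with AR quiver $Q$ is $k$-linearly equivalent to $\operatorname{proj}\Lambda_r$ for some $r\in m+V_{>0}$.*

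*Proof.* Write the category as $\operatorname{proj}\Lambda$. Choosing irreducible morphisms gives a surjection $kQ\to\Lambda$. Let $I$ be its kernel; in this proof $J$ denotes the arrow ideal of $kQ$.

The morphism $(a)_a:v\to\bigoplus v'$ is minimal left almost split, so it begins an AR triangle. The second morphism of this triangle has irreducible components. Lift them to elements $b_a\in\gamma_a\,\sigma a+J^2$, with $\gamma_a\in k^\times$, and put $r_v=\sum_a ab_a\in I$.

The triangle makes $e_{tv}\Lambda\to\bigoplus e_{v'}\Lambda\to e_v\Lambda$ exact. This says that $e_vI=r_v\,kQ+e_vJI$. Hence $I=(r_v)_v+J^N$ for all large $N$.

It remains to arrange that all $\gamma_a=1$. Rescaling arrows and relations multiplies $\gamma_a$ by $\mu_v\nu_a\nu_{\sigma a}$, where $v$ is the source of $a$. This defines a homomorphism of tori
$$(k^\times)^{Q_0}\times(k^\times)^{Q_1}\to(k^\times)^{Q_1}.$$
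A character that is trivial on its image is a family of integers $n_a$ with $n_a+n_{\sigma a}=0$ for all $a$ and $\sum_{a:\,v\to v'}n_a=0$ for all $v$. Since $\sigma^2=t$, such a family is an antisymmetric flow on $\Delta$ with zero divergence. It vanishes because $\Delta$ is a tree. So the homomorphism is surjective, and we can take all $\gamma_a=1$.

Now $\operatorname{gr}\Lambda$ is a quotient of $\Lambda_m$. So $J^{h-1}\subset I$ and $\Lambda=\Lambda_r$. ∎

## 3. The orbit problem

Adjoin to $Q$ new arrows $\theta_v:v\to tv$, counted with length 2. In the resulting path algebra, kill the paths of length greater than $h$ and those containing two new arrows. The quotient is $A\oplus M$, where $M$ is the bimodule generated by $\theta=\sum\theta_v$. Each $r\in V$ defines a bimodule map $\partial_r:M\to A$ by $\theta_v\mapsto r_v$. Its image is $I(r)$.

Let $H$ be the group of automorphisms $f$ of $A\oplus M$ that fix the vertices and satisfy
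$$f(a)\in a+J^2,\qquad f(\theta_v)\in\theta_v+JM+MJ .$$
The longer parallel terms can be chosen freely. So $H$ is a connected unipotent group. It acts linearly on $V$ by $\partial_{f\cdot r}=f\partial_rf^{-1}$, and it acts trivially on each $V_{\ge j}/V_{>j}$. Since $I(f\cdot r)=f(I(r))$, we have $\Lambda_{f\cdot r}\cong\Lambda_r$.

The Lie algebra $\mathfrak h=\bigoplus_{j\ge1}\mathfrak h_j$ consists of the corresponding derivations, with $\mathfrak h_j$ raising length by $js$. It acts by $\xi\cdot r=\xi(r)-\partial_r(\xi\theta)$.

Let $r\in m+V_{>0}$. The $m_v$ are linearly independent, so $I(r)\cap J^3=JI(r)+I(r)J$. Therefore
$$\mathfrak h\cdot r=\{\xi(r):\xi\in\mathfrak h\}+\bigl(I(r)\cap V_{>0}\bigr). \tag{3.1}$$

Define the *obstruction spaces* $O_j=V_j/\mathfrak h_j\cdot m$ for $j\geq 1$, and write $[c]$ for the class of $c\in V_j$. The following is proved in Section 4.

**Proposition 3.1.** *We have $O_j=0$ for $j\notin B$. For $j\in B$, the class $[c_j]$ is a basis of $O_j$.*

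Say that $r$ has *height $j$* if $r\in m+c+V_{>j}$ with $c\in V_j$ and $[c]\ne0$.

**Lemma 3.2.** *Every $H$-orbit in $m+V_{>0}$ contains $m$ or an element of some height $j$. In the second case, $c$ can be replaced within the orbit by any element of the same class.*

*Proof.* For $\xi\in\mathfrak h_j$, let $f\in H$ equal $1+\xi$ on all arrows, old and new. Then $f\cdot r\equiv r+\xi\cdot m$ modulo $V_{>j}$. Apply this for $j=1,2,\dots$ in turn. ∎

We need an Euler derivation. Choose a lift $(\delta,i_v)$ of each vertex $v$ of $Q$. For a path $q:v\to v'$, put
$$\operatorname{wt}(q)=(|q|+i_v-i_{v'})/s\in\mathbb Z,\qquad E(q)=\operatorname{wt}(q)\,q.$$
Then $E$ is a derivation of $A$ that preserves $I(m)$. If $r$ has weight components $r_{(i)}$, put
$$r^\flat:=E(r)-\sum_v\operatorname{wt}(m_v)\,r_v=\sum_i i\,r_{(i)}. \tag{3.2}$$

**Lemma 3.3.** *Let $r$ have height $j$, and put $d=2+js$. Then $\Lambda_r/\operatorname{rad}^d\cong\Lambda_m/\operatorname{rad}^d$, but $\Lambda_r/\operatorname{rad}^{d+1}\not\cong\Lambda_m/\operatorname{rad}^{d+1}$. In particular, the algebra $\Lambda_r$ determines $j$.*

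*Proof.* The first claim is clear. Suppose that $\iota:\Lambda_m/\operatorname{rad}^{d+1}\to\Lambda_r/\operatorname{rad}^{d+1}$ is an isomorphism. By Proposition 2.1, $\operatorname{gr}\iota$ is an automorphism of the source, so we may assume that it is the identity. After conjugating by an element of $1+\operatorname{rad}$, we may also assume that $\iota$ fixes the vertices.

The derivation $\iota E\iota^{-1}$ then lifts to a derivation $E+\xi$ of $A$, with $\xi\in\mathfrak h$. This lift preserves $I(r)+J^{d+1}$. Hence
$$r^\flat+\xi(r)\in\bigl(I(r)+J^{d+1}\bigr)\cap J^3=JI(r)+I(r)J+J^{d+1}\subset I(m)+J^{d+1}.$$
Modulo $J^{d+1}$, the left side is $jc+\xi(m)$. Its component of length $d$ gives $j[c]=0$. But $j\in B$ is non-zero in $k$, a contradiction. ∎

The next lemma reduces uniqueness to linear algebra. Its first step rules out inseparability of the orbit map.

**Lemma 3.4.** *Let $r\in m+c+V_{>j}$ with $c\in V_j$. If $V_{>j}\subset\mathfrak h\cdot r$, then $m+c+V_{>j}\subset H\cdot r$.*

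*Proof.* Bars denote reduction modulo $V_{>j}$. Orbits of a unipotent group on an affine variety are closed [Bo, 4.10].

Let $W$ be a graded complement of $\mathfrak h\cdot\bar m$ in $\bar V_{>0}$. The orbit $H\cdot\bar m$ meets $\bar m+W$ only in $\bar m$. Otherwise some $f\cdot m$ would have a height, contrary to Lemma 3.3. The dimension inequality for intersections in affine space gives
$$\dim H\cdot\bar m\le\dim\bar V_{>0}-\dim W=\dim\mathfrak h\cdot\bar m.$$

Since $H$ fixes $\bar c$, we have $H\cdot\bar r=H\cdot\bar m+\bar c$ and $\mathfrak h\cdot\bar r=\mathfrak h\cdot\bar m$. Let $Z\subset V$ be the preimage of $H\cdot\bar r$. It is irreducible, and
$$\dim Z\le\dim\mathfrak h\cdot\bar r+\dim V_{>j}=\dim\mathfrak h\cdot r\le\dim H\cdot r .$$
The orbit $H\cdot r$ is closed and contained in $Z$. So it equals $Z$, which contains $m+c+V_{>j}$. ∎

## 4. The obstruction spaces

We prove Proposition 3.1. Put $d=2+js$, $\psi=\varphi^j$ and $F=tg^j=[\psi,d]$. We may assume $d\le h-2$, since otherwise $V_j\subset I(m)$. We write $\omega$ for an involution of $\Delta$.

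Lift paths to $\mathbb Z\Delta$. By (3.1), an element of $O_j^*$ is a $g$-invariant function $\lambda$ on the paths $v\to Fv$, extended linearly, such that:

- **(T1)** $\lambda$ vanishes on the mesh ideal;
- **(T2)** $\lambda(bq)=-\lambda(q\cdot Fb)$ for every arrow $b:v\to v'$ and every path $q:v'\to Fv$.

Indeed, the derivation that sends $\sigma b$ to $q$ and the other arrows to zero sends $m$ to $bq+q\cdot Fb$.

Applying (T2) $d$ times gives $\lambda\circ F=(-1)^d\lambda$, so $\lambda\circ t=(-1)^d\lambda$. If $d$ is odd, then $s$ is odd and $g^2=t^s$, so $2\lambda=0$. Thus $\lambda$ is always $t$-invariant. It is therefore a function on the walks $\delta_0,\dots,\delta_d$ in $\Delta$ with $\delta_d=\psi\delta_0$, and $g$-invariance becomes $\varphi$-invariance. We first solve (T1) and (T2), and check $\varphi$-invariance in §4.6.

### 4.1. Type $A_n$

Number the vertices $1,\dots,n$.

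Suppose $\psi=1$. A closed walk has, after rotation, a peak $i,i+1,i$. The mesh relation at $i$ replaces it by $i,i-1,i$ up to sign, or kills it if $i=1$. The sum of the labels decreases, so $\lambda=0$. We call this the *peak argument*.

Suppose $\psi=\omega$, so that $d\le n-1$ and $d\equiv n+1\pmod 2$. Every sign sequence $(\epsilon_1,\dots,\epsilon_d)$ is the sequence of steps of a unique walk in $\mathbb Z$ with $\delta_0+\delta_d=n+1$. This walk stays in $[1,n]$, because $|2\delta_i-(n+1)|\le d$.

So (T1) says that exchanging adjacent opposite signs negates $\lambda$. Condition (T2) says that
$$\lambda(\epsilon_1,\dots,\epsilon_d)=-\lambda(\epsilon_2,\dots,\epsilon_d,-\epsilon_1).$$
These moves connect all sequences. We already know that $2\lambda=0$ for odd $d$. For even $d$ this follows from
$$\lambda(-+\cdots+)=-\lambda(+\cdots+)=\lambda(+\cdots+-)=(-1)^{d-1}\lambda(-+\cdots+).$$
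Hence non-zero solutions exist exactly when $p=2$, and they are the constant functions.

### 4.2. Reduction to the branch vertex

In types $D$ and $E$ we have $d=2l$ with $l\geq 2$. Let $\Pi$ be the preprojective algebra, that is, the mesh algebra for $g=t$. Multiplying $\lambda$ by $(-1)^{\chi(\delta_0)}$ turns it into a *$\psi$-trace* on $\Pi_{2l}$: a linear form with $\lambda(qq')=\lambda(q'\psi(q))$.

Let $o$ be the branch vertex. We use the well-known presentation
$$K:=e_o\Pi e_o=\begin{cases}k\langle x,y,z\rangle/(x^2,\ y^2,\ z^{n-2},\ x+y+z)&\text{for }D_n,\\ k\langle x,y,z\rangle/(x^2,\ y^3,\ z^{n-3},\ x+y+z)&\text{for }E_n.\end{cases}$$
We grade $K$ by the number of letters.

**Claim.** *For $l\geq 1$, restriction identifies the $\psi$-traces on $\Pi_{2l}$ with the $\psi$-traces on $K_l$ that vanish on the $l$-th power of each letter fixed by $\psi$.*

Call a walk *confined* if it stays in the union of $o$ and one $\psi$-fixed arm. A trace vanishes on confined walks, by the peak argument with the arm numbered from its tip. Every other walk from some $\delta$ to $\psi\delta$ passes through $o$. So restriction is injective and takes values in the stated space.

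Conversely, extend a trace on $K_l$ by rotating walks to $o$, and by zero on confined walks. The two rules agree, because a confined walk at $o$ is a multiple of a power of a fixed letter. To check (T1), consider a relation $q\,m_\delta\,q'$. If $q$ or $q'$ meets $o$, it rotates to a relation in $K$. Otherwise all its terms are confined. This proves the claim.

### 4.3. Type $D_n$

Let $\psi\in\{1,\omega\}$, where $\omega$ exchanges $x$ and $y$, and let $2\le l\le n-2$. The space $K_l$ is spanned by the two alternating words in $x,y$. Their sum is $\pm z^l$, and the only relation between them is $z^{n-2}=0$.

If $\psi\ne\omega^l$, twisted rotation of either word produces a square, so $\lambda=0$. If $\psi=\omega^l$, it exchanges the two words, and the condition $\lambda(z^l)=0$ becomes $2\lambda=0$. So there is a one-dimensional solution space exactly when $p=2$ and $\psi=\omega^l$.

If $\psi$ has order three, then $n=4$ and $l=2$. Label the arms so that $\psi x=y$. The space $K_2$ is spanned by $xy$, and $\lambda(xy)=\lambda(y^2)=0$.

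### 4.4. Type $E_n$ with $\psi=1$

This case is the computation of $\Pi/[\Pi,\Pi]$, due to Schedler [Sch]. We include a short proof because we need explicit generators.

Put $\nu=n-3$. We have $l\le5,8,14$ for $n=6,7,8$ respectively. Eliminate $z$. A solution is then a function on cyclic words in the blocks $\mathbf2=xy$ and $\mathbf3=xyy$. The remaining conditions are
$$\lambda\bigl(w\,(x+y)^{l-|w|}\bigr)=0\qquad\text{for all words $w$ in $x,y$ with }|w|\le\max(0,l-\nu).$$
In the equation for $w$, the coefficient of a cyclic word is the number of its distinct rotations that begin with $w$.

If $l\le\nu$, only the empty word occurs. For $l=2,3,4,5$ it gives, respectively,
$$2\lambda(\mathbf2)=0,\qquad3\lambda(\mathbf3)=0,\qquad2\lambda(\mathbf{22})=0,\qquad5\lambda(\mathbf{23})=0.$$

Let $l>\nu$. The equations for $w=x,y$ are equivalent to those counting occurrences of the single blocks $\mathbf 2$ and $\mathbf 3$. Further, $x$ forces $y$ on both sides, and $yy$ forces $x$ on both sides. So any longer $w$ that occurs counts either the letters $x$ or the occurrences of a pattern of consecutive blocks. The shortest word detecting a pattern of at least two blocks has length 5 plus the sum of its interior blocks.

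The equations are therefore indexed by the patterns $\mathbf2$ and $\mathbf3$, and by the longer patterns with interior sum at most $l-\nu-5$. Occurrences are counted per primitive period. In the table, a cyclic word in parentheses stands for its $\lambda$-value.

| $l>\nu$ | patterns | expressions that must vanish |
|---|---|---|
| 4 | 2 | $(22)$ |
| 5 | 2 | $(23)$ |
| 6 | 2; 3 | $(222)$; $(33)$ |
| 7 | 3 | $(223)$ |
| 8 | 2; 3 | $(2222)+(233)$; $2\,(233)$ |
| 9 | 2; 3 | $3\,(2223)$; $(2223)+(333)$ |
| 10 | 33; 23; 22 | $(2233)$; $(2233)+(2323)$; $(22222)+(2233)$ |
| 11 | 22; 33; 23 | $3\,(22223)$; $2\,(2333)$; $(22223)+(2333)$ |
| 12 | 323; 223; 222; 33 | $(22323)$; $(22233)+(22323)$; $(222222)+(22233)$; $(22233)+(3333)$ |
| 13 | 333; 233; 223 | $(22333)$; $(22333)+(23233)$; $(222223)+(22333)$ |

For $l=8,9$ these are all the equations. In the other rows they force $\lambda=0$.

For $l=14$, let $\lambda_0,\dots,\lambda_4$ be the values on $(2222222)$, $(222233)$, $(222323)$, $(223223)$ and $(23333)$. The equation of a pattern is the sum of those of its two extensions on either side. So the following system is complete:
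$$\begin{array}{ll}
2222:\ \lambda_0+\lambda_1=0,&2223,\ 3222:\ \lambda_1+\lambda_2=0,\\
3223:\ \lambda_3=0,&232:\ 2\lambda_2+\lambda_3=0,\\
323:\ \lambda_2+\lambda_4=0,&233,\ 332:\ \lambda_1+\lambda_4=0,\\
333:\ 2\lambda_4=0.&
\end{array}$$

In conclusion, the solution space is one-dimensional in the following cases and zero otherwise.

- $p=2$, with $l=2$ for $E_6$, $l=2,4,8$ for $E_7$, and $l=2,4,8,14$ for $E_8$. The solution is non-zero on $(xy)^{l/2}$.
- $p=3$, with $l=3$, and also $l=9$ for $E_8$. The solution is non-zero on $(xy^2)^{l/3}$.
- $p=5$, with $l=5$ for $E_8$. The solution is non-zero on $xyxy^2$.

### 4.5. Type $E_6$ with $\psi=\omega$

Here $K=k\langle y,z\rangle/(y^3,z^3,(y+z)^2)$, the involution $\omega$ exchanges $y$ and $z$, and $2\le l\le5$.

Extend a word of $l$ letters to a bi-infinite sequence in which shifting by $l$ exchanges the letters. Twisted rotation shifts this sequence, and $\lambda$ vanishes if there is a run of length three. The remaining classes are given by their run lengths. These are the cyclic compositions of $l$ into an odd number of parts equal to 1 or 2:
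$$(2);\qquad(111);\qquad(211);\qquad(221),\ (11111).$$

The equations are $\lambda(w(y+z)^2)=0$ for $|w|=l-2$. By symmetry we may assume that a non-empty $w$ starts with $y$.

- For $l=2$ we get $4\lambda(2)=0$.
- For $l=3$, the word $w=y$ gives $\lambda=0$.
- For $l=4$, the word $w=yy$ gives $\lambda=0$.
- For $l=5$, the words $yyz$ and $yzz$ give $2\lambda(221)=0$, and $yzy$ gives $\lambda(221)+\lambda(11111)=0$.

So there is a one-dimensional solution space exactly when $p=2$ and $l\in\{2,5\}$. The solutions are non-zero on $yz$ and $yzyzy$ respectively.

### 4.6. Invariance

For $p=2$, each solution space is a line defined over $\mathbb F_2$, so $\varphi$ acts trivially on it. For $p=3,5$, the only case with $\varphi\ne1$ is ${}^2E_6$ with $l=3$. There
$$\lambda(\omega(xy^2))=\lambda(xz^2)=\lambda\bigl(x(x+y)^2\bigr)=\lambda(xy^2).$$
So all solutions are $\varphi$-invariant.

Substituting $\psi=\varphi^j$ and $d=2+js$ gives the table defining $B$. For example, in type $D$ the condition $\varphi^j=\omega^{1+js/2}$ means that $j$ is odd and $\varphi=\omega^{1+s/2}$. In each case $\lambda(c_j)\neq0$. This proves Proposition 3.1. ∎

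## 5. The first obstruction absorbs the others

**Proposition 5.1.** *For each $j\in B$ there is an $r$ of height $j$ with $V_{>j}\subset\mathfrak h\cdot r$.*

Say that $r$ *kills* $i$ if $\mathfrak h\cdot r$ contains an element of $V_{\ge i}$ whose component of weight $i$ has non-zero class. For $\xi\in\mathfrak h_i$ we have $\xi\cdot r\equiv\xi\cdot m$ modulo $V_{>i}$. By Proposition 3.1 and descending induction on the weight, it suffices to find an $r$ of height $j$ that kills every $i\in B$ with $i>j$.

There is nothing to prove for $j=\max B$. The cases that remain are:

- types $A$ and $D$ with $p=2$;
- $E_7$ and $E_8$ with $p=2$ and $s=2$;
- $E_8$ with $p=3$ and $s\in\{2,4\}$.

### 5.1. Types $A$ and $D$

Here $p=2$ and $j$ is odd.

Suppose that $\zeta\in\bigoplus_v e_vJe_v$ has central image in $\Lambda_r$. The derivation $\xi(a)=\operatorname{wt}(a)\,\zeta a$ satisfies $\xi(r)\equiv\zeta E(r)$ modulo $I(r)$. By (3.1) and (3.2),
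$$\zeta\,r^\flat\in\mathfrak h\cdot r. \tag{5.1}$$
We shall construct such a $\zeta$ with leading term of length $2s$.

Call a vertex of $Q$ *inner* if it lies over the branch vertex of $D_n$, or over one of the one or two middle vertices of $A_n$. The *outer arms* are the long arm of $D_n$ and the two arms on either side of the middle of $A_n$. We take $r=m+c$, where $c$ is one path starting at an inner vertex. All computations below take place in $\Lambda_r$.

At a vertex of an outer arm, or at the inner vertex to which it is attached, let $z$ be the path going one step towards the tip and back. Put $z=0$ at the tip. The mesh relations along the arm say that $z$ also equals the path going one step inwards and back. Hence powers of $z$ commute with the arrows of the arm, including those joining it to the inner vertex. On the outer arms, $\zeta$ will be a linear combination of powers of $z$ that are closed paths in $Q$. It remains to check the middle of the diagram.

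**Type ${}^2A_n$ with $n$ even.** The inner vertices form an oriented cycle of odd length $s$. Let $u$ be the sum of its arrows. Fix an inner vertex $v$ and put $c=e_vu^{2+js}$. The inner relations say that $z=(1+e_vu^{js})u^2$.

Exactly one of any $s$ consecutive steps of length two starts at $v$. So $z^s=u^{2s}(1+u^{js})$ at every inner vertex. This commutes with the arrows of the cycle. Hence $\zeta=z^s$ is central.

In the other two cases put $\rho=s/2$. The inner vertices are $o_i$, for $i\in\mathbb Z/\rho$. Consider the paths of length two that enter one of the two arms (type $A$) or one of the two short arms (type $D$). Label them $u_i:o_i\to o_{i+1}$, for $i\in\mathbb Z/2\rho$, so that $u_iu_{i+1}$ enters the same arm twice in type $A$, and different arms in type $D$. The two paths starting at $o_i$ are then $u_i$ and $u_{i+\rho}$. This labelling is possible because $\varphi=\omega$ in type $A$ and $\varphi=\omega^{\rho+1}$ in type $D$.

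**Type ${}^2A_n$ with $n$ odd.** Put $X=u_0\cdots u_{\rho-1}$ and $c=X^ju_0$. The inner relations are
$$u_\rho=(1+X^j)u_0,\qquad u_{i+\rho}=u_i\quad(0<i<\rho).$$
They express every $u_i$ through the single oriented cycle $u_0,\dots,u_{\rho-1}$. So any two closed paths at $o_i$ formed from the $u$'s commute.

The values of $z^s$ at $o_i$ for the two arms are $YY'$ and $Y'Y$, where $Y=u_i\cdots u_{i+\rho-1}$ and $Y'=u_{i+\rho}\cdots u_{i+2\rho-1}$. They agree. Hence $\zeta=z^s$ is well defined and central.

**Type $D_n$ or ${}^2D_n$.** Put $u=\sum u_i$ and $c=u_0u_1\cdots u_{j\rho}$. The relations on the short arms give $u_iu_{i'}=0$ unless $i'=i+1$. The inner relations say that $z=u+c$. Put
$$\eta=u^{2\rho},\qquad \eta_1=\sum_{i=0}^{\rho-1}u_{-i}u_{1-i}\cdots u_{2\rho-1-i},\qquad e=\frac{j+1}2.$$
The element $\eta$ commutes with every $u_i$.

A non-zero term of $(u+c)^\rho$ contains $c$ at most once, so $z^\rho=u^\rho+\eta_1^e$. Also $u^\rho\eta_1^e+\eta_1^eu^\rho=\eta^eu^\rho$ and $\eta_1^{2e}=\eta^e\eta_1^e$. Squaring gives
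$$\eta=z^{2\rho}+\eta^ez^\rho .$$
By repeated substitution and nilpotence, $\eta=P(z^\rho)$ for a polynomial $P(T)=T^2+\text{higher terms}$.

Define $\zeta$ to be $\eta$ at the inner vertices and $P(z^\rho)$ on the long arm. Write $u_i=a_ib_i$ as a product of arrows. At the vertex through which $u_i$ passes, define $\zeta$ to be $b_iu_{i+1}\cdots u_{i+2\rho-1}a_i$. Since $b_ia_{i'}=0$ unless $i'=i+1$, the element $\zeta$ commutes with all $a_i$ and $b_i$. So it is central.

**Conclusion.** Let $i=j+2f\in B$ with $f\geq1$. Apply (5.1) to $\zeta^f$. The resulting element lies in $V_{\geq i}$. In type $A$, its component of weight $i$ is the single path $z^{sf}c$. In type $D$, that component is $\eta^fc$, which equals the alternating path $u_0\cdots u_{i\rho}$ modulo $I(m)$. Both have non-zero class, by §4.1 and §4.3. So $r$ kills $i$.

### 5.2. Type $E$ with $s=2$: taking $p$-th powers

Now $Q$ is the double of $\Delta$, and $V$ consists of closed paths. Orient $\Delta$ so that every vertex is a source or a sink, with $o$ a source. Changing the signs of the relations, and of the $\theta_v$, at the sinks affects nothing in Section 3. So we may write $m=\sum_a[a,a^*]$, summing over the arrows of this orientation. Then
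$$\{\xi(m):\xi\in\mathfrak h_i\}=[A,A]\cap V_i,\qquad O_i=(\Pi/[\Pi,\Pi])_{2i+2}.$$

We use the classical fact that, for any algebra $R$ of characteristic $p$, the $p$-th power induces an additive map on $R/[R,R]$. Its relevance for preprojective algebras was observed by Schedler [Sch].

Consider the following condition on $r$:
$$[A,A]\cap V_{>0}\subset\mathfrak h\cdot r. \tag{U}$$

**Lemma 5.2.** *Let $r\in m+V_{>0}$.*

1. *Suppose that some $\kappa\in1+(I(r)\cap V)$ satisfies $\kappa\,\xi(r)\in[A,A]$ for all $\xi\in\mathfrak h$. Then* (U) *holds.*
2. *If* (U) *holds, then $(r-m)^{p^e}\in\mathfrak h\cdot r$ for all $e\ge1$.*

*Proof.* (1) The elements $\kappa\,\xi(r)$ lie in $\mathfrak h\cdot r$ by (3.1). They form a subspace of $[A,A]\cap V_{>0}$ whose leading terms include all the $\xi(m)$ with $\xi$ homogeneous. So they fill this space.

(2) Modulo $I(r)\cap V_{>0}$, the element equals $(-m)^{p^e}$, which lies in $[A,A]\cap V_{>0}$. ∎

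One source of examples is the multiplicative preprojective relation of Crawley-Boevey and Shaw [CBS], studied in Dynkin type in [Ka]. Put
$$\Theta=\prod_a(1+aa^*)(1+a^*a)^{-1}.$$
Then $\Theta-1\in m+V_{>0}$. Modulo $[A,A]$ we have
$$\Theta^{-1}\xi(\Theta)\equiv\sum_a\Bigl((1+aa^*)^{-1}\xi(aa^*)-(1+a^*a)^{-1}\xi(a^*a)\Bigr)\equiv0 .$$
So $\Theta-1$ satisfies (U).

Order the product so that the component of $\Theta$ at $o$ is $(1+x)(1+y)(1+z)$. Its components at the other vertices consist of confined walks, so they contribute nothing to the classes below.

**The case $p=2$.** For $j=1$, take $r=\Theta-1$. Its class of weight one is
$$[xy+xz+yz]=[xy-z^2]=[xy]\ne0.$$
For $j=3,7$, take $r=m+(xy)^{(j+1)/2}$. A derivation sends a square to a commutator, so Lemma 5.2(1) applies with $\kappa=1$.

In all three cases $r$ has height $j$ and satisfies (U). By Lemma 5.2(2) and §4.4, it kills those of the weights $3$ and $7$ that exceed $j$. Weight 13 is treated in §5.3.

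**The case $p=3$, $\Delta=E_8$, $j=2$.** Put $r'=(\Theta-1)-\frac12(\Theta-1)^2$. It generates the same ideal as $\Theta-1$, and $\xi(r')\equiv\xi(\Theta)$ modulo that ideal. So $r'$ satisfies (U).

Up to weight one, $r'$ is the logarithm of $\Theta$. Its component of weight one is therefore $\frac12\sum_a\bigl((a^*a)^2-(aa^*)^2\bigr)$ plus commutators, and so lies in $[A,A]$. Its component of weight two has class $[xyz]=-[xy^2]$.

Remove the component of weight one by an element of $H$ that fixes the $\theta_v$, and call the result $r$. This element acts as an automorphism of $A$, so it preserves the graded subspace $[A,A]$. Hence $r$ still satisfies (U), and its class of weight two is still $-[xy^2]$. By Lemma 5.2(2) and §4.4, $r$ kills $8$.

### 5.3. The top weight for $E_8$ in characteristic 2

Let $r\in m+c+V_{>j}$ be one of the three elements chosen above, with $j\in\{1,3,7\}$, and put $\Lambda=\Lambda_r$. We must show that $r$ kills $13$.

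**Step 1: $\Lambda$ is not symmetric.** By §4.2 and §4.4, $\dim\Pi/[\Pi,\Pi]=8+4=12$. The associated graded of $\Lambda/[\Lambda,\Lambda]$ is a quotient of this space. The class $[c]$ dies in the quotient, because $r-m\in I(r)+[A,A]$. Thus $\dim\Lambda/[\Lambda,\Lambda]\le11$.

The element $r$ is defined over $\mathbb F_2$. Lift it to an element of $m+V_{>0}$ over $\mathbb Z_{(2)}$. By Proposition 2.1, the resulting algebra has fibres of equal dimension, so it is free over $\mathbb Z_{(2)}$. Over $\mathbb C$ it is the preprojective algebra, by Proposition 3.1 and Lemma 3.2.

The centre of the complex preprojective algebra of $E_8$ has Hilbert series $1+T^{12}+T^{20}+T^{24}+8T^{28}$ ([EE]; see also [Eu, §3]). So it has dimension 12. The centre is the kernel of a linear map, so its dimension cannot drop on reduction modulo 2. Hence $\dim Z(\Lambda)\ge12$.

A symmetric algebra satisfies $\dim Z(\Lambda)=\dim\Lambda/[\Lambda,\Lambda]$. So $\Lambda$ is not symmetric.

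**Step 2: $(xy)^7\in[\Lambda,\Lambda]$.** Otherwise some trace $\lambda$ on $\Lambda$ is non-zero on $(xy)^7$. The socle of $\Lambda$ is $\Pi_{28}=\bigoplus_ve_v\Pi_{28}e_v$, and these summands are its minimal right ideals.

For any arrow $a:v\to v'$ there is a path $q$ of length 27 such that $aq$ spans the summand at $v$. Since $\lambda(aq)=\lambda(qa)$ and $\Delta$ is connected, $\lambda$ is non-zero on every summand. So $\lambda$ is a symmetrizing form, contrary to Step 1.

**Step 3.** By Step 2, $(xy)^7=b+b'$ in $A$, where $b\in[A,A]\cap V$ and $b'\in I(r)\cap V$. The part of $b'$ of length two is some $\sum_v\beta_vm_v$, and it lies in $[A,A]$. As $\Delta$ is connected, all $\beta_v$ equal one scalar $\beta$. By (U) and (3.1),
$$(xy)^7-\beta(r-m)=(b+\beta m)+(b'-\beta r)\in\mathfrak h\cdot r .$$
Reducing modulo $V_{>j}$ gives $\beta[c]=0$, so $\beta=0$. Thus $(xy)^7\in\mathfrak h\cdot r$, and $r$ kills $13$.

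### 5.4. Type $E_8$ with $p=3$ and $s=4$

Here $B=\{1,4\}$. Use primes for the objects with $s=4$, and no primes for those with $s=2$.

The map $Q'\to Q$ is a double covering. Sending a path to the sum of its two lifts gives a homomorphism $\pi:A\to A'$, with $\pi(m)=m'$ and $\pi(V_{2i})\subset V'_i$. By Section 4, the spaces $O_{2i}^*$ and $(O'_i)^*$ consist of the same functions on walks. Since $\pi$ multiplies their values by $2\neq0$, it preserves non-zero classes.

Put $r=m-xy^2$. By Lemmas 3.2 and 3.4, it lies in the orbit of the element constructed in §5.2. So $V_{>2}\subset\mathfrak h\cdot r$. Choose $\xi\in\mathfrak h$ with $\xi\cdot r=(xy^2)^3$.

Since $r$ has only even weights, we may replace $\xi$ by its part of even weight. This part lifts to $\xi'\in\mathfrak h'$, with $\xi'\cdot\pi(r)=\pi\bigl((xy^2)^3\bigr)$. So $\pi(r)$ has height $1$ and kills $4$.

This completes the proof of Proposition 5.1. ∎

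## 6. Proofs of the main results

**Proof of Theorem A.** By (XZA) and Proposition 2.2, the category is $\operatorname{proj}\Lambda_r$ for some type and some $r\in m+V_{>0}$. By Lemma 3.2 and Proposition 3.1, we may assume that $r=m$ or that $r$ has height $j\in B$.

Suppose that $r$ has height $j$. Multiplying all arrows by $\mu\in k^\times$ and dividing $r$ by $\mu^2$ multiplies its class in the line $O_j$ by $\mu^{js}$. So we can make this class equal to that of the element given by Proposition 5.1. By Lemmas 3.2 and 3.4, the two elements then lie in one $H$-orbit.

Thus all elements of height $j$ define isomorphic algebras. One of these elements is $m+c_j$, so $\Lambda_r\cong\Lambda(\Delta,g,j)$.

The algebra determines its quiver $Q$. It determines $t$ through the resolutions of the simple modules in the proof of Proposition 2.1. So it determines the type. It determines $j$ by Lemma 3.3.

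By Proposition 2.1 and (M), each $\operatorname{proj}\Lambda(\Delta,g,j)$ has an algebraic triangulated structure. Again by (M), any two enhancements with this underlying linear category are Morita equivalent, so their triangulated categories are equivalent. ∎

**Proof of Corollary B.** If $p=0$ or $p\geq 7$, then $B=\varnothing$ for every type, so every finite triangulated category is standard. The connected standard algebraic ones are orbit categories by [Am, Theorem 7.2] and [Ke]. For $p=2,3,5$, the set $B(E_8,t,p)$ is non-empty. ∎

**Proof of Corollary C.** Tensoring the bimodule resolution with any module embeds a twist of that module in a projective. So $\Lambda$ is self-injective.

Extend scalars to the algebraic closure and pass to the basic algebra. The third bimodule syzygy remains stably isomorphic to an invertible bimodule. By (M) and Theorem A, each non-simple block is some $\Lambda(\Delta,g,j)$.

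In characteristic zero these blocks are mesh algebras, which are periodic [BBK, AS]. In characteristic $p>0$ they are defined over $\mathbb F_p$. By Proposition 2.1 over $\mathbb F_p$, the third syzygy is then the twist by an automorphism of a finite ring. This automorphism has finite order, so again the blocks are periodic.

Hence, for some $N>0$, the bimodules $\Omega^N_{\Lambda^e}\Lambda$ and $\Lambda$ become stably isomorphic over the algebraic closure, and so over a finite extension. Restricting scalars and applying the Krull–Schmidt theorem shows that they are stably isomorphic over the original field.

Neither has a projective summand. The first is a minimal syzygy over the self-injective algebra $\Lambda^e$, and the second is a twist of one. So they are isomorphic. ∎
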